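\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mc}{\mathcal}

\begin{document}

\title[Simplicial volume and a curvature integral]{Simplicial volume and a curvature integral on nonpositively curved manifolds}
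\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the simplicial volume of a closed nonpositively curved $n$-manifold from below by the integral of a pointwise curvature invariant. In particular the simplicial volume is positive if the $(\lfloor n/2\rfloor+1)$-Ricci curvature is negative at one point. We also obtain Gromov's positivity conjecture, in every dimension, for Einstein metrics and for metrics whose Ricci curvature is sufficiently pinched at one point.
\end{abstract}

\maketitle

\section{Introduction and Results}

For a real singular chain $z=\sum a_i\sigma_i$ put $|z|_1=\sum|a_i|$, and for a homology class $\alpha$ let $\|\alpha\|_1$ be the infimum of $|z|_1$ over the cycles representing it. The \emph{simplicial volume} of a closed connected oriented manifold $M$ is $\|M\|=\|[M]\|_1$. If $M$ is not orientable, one takes half the value for its orientable double cover. Up to dimensional constants, $\|M\|$ is a lower bound for the minimal volume and for the $n$-th power of the minimal entropy, where $n=\dim M$ (\cite{Gromov}).

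The simplicial volume is positive for negatively curved manifolds (\cite{Gromov,IY}) and for locally symmetric spaces of noncompact type (\cite{LS,BK}), and it vanishes for flat manifolds and graph manifolds. The following conjecture, recorded in \cite{Savage}, would account for both positivity results.

\begin{conj}[Gromov]\label{conj:Gromov}
If $M$ is closed, with sectional curvature $K\le 0$ and $\Ric<0$, then $\|M\|>0$.
\end{conj}

Let $M^n$ be closed and nonpositively curved. For $n\ge3$, Connell and Wang \cite{CW2} proved that $\|M\|$ is at least a dimensional constant times $\int_M u^n\,dV$, where $u(x)$ is the least principal curvature at $x$ of a horosphere through $x$. Extending \cite{CW1}, they also showed that $\|M\|>0$ if $\Ric_{\lfloor n/4\rfloor+1}<0$ at one point. Here $\Ric_{r+1}<0$ at $x$ means that, for each nonzero $v\in T_xM$, the kernel of $R(\cdot,v)v$ in $T_xM$ has dimension at most $r$. Thus $r=1$ is negative sectional curvature and $r=n-1$ is negative Ricci curvature. Conjecture \ref{conj:Gromov} holds in dimension three (see \cite{CW2}), and in dimension four by the work of Connell, Ruan and Wang \cite{CRW1} and of Kim and Wan \cite{KW}. Positivity is also known when there is an isolated closed totally geodesic hypersurface (\cite{CRW2}).

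The function $u$ vanishes at every point lying on a flat of dimension two or more. We prove an integral bound whose integrand can remain positive along flats of dimension up to $n/2$.

\begin{defn}\label{def:kappa}
For $2\le k\le n$ and $x\in M$, let
\[
\kappa_k(x)=\inf\sum_{i\ne j}|K(v_i,v_j)|\,\la_i\la_j ,
\]
where the infimum runs over all orthonormal $v_1,\dots,v_k\in T_xM$ and all positive $\la_1,\dots,\la_k$ with product $1$. We call $\kappa=\kappa_n$ the \emph{balanced scalar curvature}.
\end{defn}

This is a symmetric version, for the curvature tensor, of Gurvits' capacity of a positive operator (\cite{Gurvits}). Clearly $0\le\kappa\le|\Scal|$.

\begin{thm}\label{thm:main}
For every $n\ge2$ there is a constant $c_n>0$ such that every closed nonpositively curved $n$-manifold satisfies
\[
\|M\|\ \ge\ c_n\int_M\kappa^{n/2}\,dV .
\]
\end{thm}

\begin{remark}
By Lemma \ref{lem:kappa}, $\kappa$ is continuous, and $\kappa(x)=0$ exactly when there are subspaces
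\begin{equation}\label{eq:pair}
W\subset V\subset T_xM,\qquad \dim W+\dim V>n,\qquad \ip{R(w,v)v}{w}=0\quad(w\in W,\ v\in V).
\end{equation}
Together with \cite{CW2}, the theorem bounds $\|M\|$ below by a multiple of $\int_M(u^n+\kappa^{n/2})\,dV$. On a higher rank locally symmetric space of noncompact type, the first term vanishes and the second is a positive constant.
\end{remark}

\begin{example}
For $n\ge3$ one cannot replace $\kappa$ by the least eigenvalue $\mu$ of $-\Ric$. Truncate the cusps of a noncompact hyperbolic manifold of finite volume, and let $M$ be the double. Near the seams the metric is $dt^2+e^{2|t|}g_0$ with $g_0$ flat. Replace $e^{|t|}$ by a smooth convex function $\varphi\ge1$ that agrees with it for $|t|\ge\eps$. Then $K\le0$ and $\mu\ge\varphi''/\varphi$. Since $\int_{-\eps}^\eps\varphi''\ge2$, H\"older's inequality shows that $\int_M\mu^{n/2}dV$ is at least a constant times $\eps^{1-n/2}$. This is unbounded on the fixed manifold $M$.
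\end{example}

\begin{cor}\label{cor:point}
Let $M^n$ be closed and nonpositively curved. Then $\|M\|>0$ if at some point $x$ one of the following holds:
\begin{enumerate}
\item[(a)] $\Ric_{\lfloor n/2\rfloor+1}<0$;
\item[(b)] the least and greatest eigenvalues $\mu_-,\mu_+$ of $-\Ric$ satisfy $\mu_->\frac{n-1}{n+1}\,\mu_+$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:Einstein}
Let $M^n$ be closed and nonpositively curved, and put $c_n'=c_n(n(n-1))^{n/2}$.
\begin{enumerate}
\item[(a)] If $\Ric=-(n-1)g$, then $\|M\|\ge c_n'\Vol(M)$.
\item[(b)] In general $\|M\|\ge c'_n\int_M|K_{\max}|^{n/2}dV$, where $K_{\max}(x)$ is the largest sectional curvature at $x$.
\end{enumerate}
\end{cor}

So Conjecture \ref{conj:Gromov} holds for Einstein metrics in all dimensions. This includes the positivity theorems of \cite{LS,BK}, with a proof that uses no Lie theory.

The method also applies below the top degree. The next statement may be compared with \cite[Theorem 2]{CW1}.

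\begin{thm}\label{thm:degrees}
Let $M^n$ be closed and nonpositively curved, and let $2\le k\le n$. If $\kappa_k>0$ everywhere, then the comparison map $H^k_b(M;\R)\to H^k(M;\R)$ is onto. In particular, if $\Ric_{r+1}<0$ everywhere, it is onto in all degrees $k\ge2r$.
\end{thm}

We do not straighten simplices. A construction of Gaifullin \cite{Gaifullin} replaces a cycle by a map from a manifold with bounded curvature and comparable volume. We then deform that map, using the following Schwarz lemma.

\begin{thm}\label{thm:Schwarz}
Let $M^n$ be closed and nonpositively curved, and let $N^k$ be a closed Riemannian manifold with $2\le k\le n$ and $\Scal_N\ge-1$. Let $\rho$ be a smooth function on $M$ with $0\le\rho\le\kappa_k^{k/2}$, and let $\eps>0$. Then every continuous map $N\to M$ is homotopic to a smooth map $f$ with
\[
(\rho\circ f)\,|\Jac f|\le1+\eps\qquad\text{everywhere on }N .
\]
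\end{thm}

Here $|\Jac f|$ is the $k$-dimensional Jacobian. The constant $1$ is optimal, as one sees from the identity map of a nonpositively curved Einstein manifold with $\Scal=-1$. The statement is a counterpart in nonpositive curvature of Llarull's theorem \cite{Llarull}.

The map $f$ solves the harmonic map equation with an added ``pressure'' term, which acts only where the Jacobian is large. The term is chosen so that the pressure plus the sum of the singular values of $df$ obeys a maximum principle. This combines the Bochner formula of Eells and Sampson \cite{ES} with a version of the classical expression for scalar curvature in an orthonormal frame (compare \cite{Nester}). The regularity proof uses the blow-up method of Giusti and Miranda \cite{GM}, and a Harnack inequality at infinity in the manner of Hildebrandt, Jost and Widman \cite{HJW}.

\section{Curvature and Maps of Small Jacobian}

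Throughout, $M^n$ is nonpositively curved and $2\le k\le n$. Our sign convention is $\ip{R(v,w)v}{w}=-K(v,w)$ for orthonormal $v,w$.

\subsection{Balanced scalar curvature}
To an orthonormal frame $v_1,\dots,v_k$ in $T_xM$ we attach the symmetric matrix $a_{ij}=\ip{R(v_i,v_j)v_i}{v_j}\ge0$. Its diagonal is zero.

\begin{lem}\label{lem:kappa}
The function $\kappa_k$ is continuous. It vanishes at $x$ if and only if, for some orthonormal $k$-frame at $x$, there are sets $I\subset I'\subset\{1,\dots,k\}$ with $|I|+|I'|>k$ and $a_{ij}=0$ on $I\times I'$. For $k=n$ this is equivalent to \eqref{eq:pair}.
\end{lem}

\begin{proof}
For a symmetric matrix $a$ with nonnegative entries, let $c(a)=\inf\sum a_{ij}e^{t_i+t_j}$, taken over $\sum t_i=0$. This function of $a$ is upper semicontinuous. If $a\neq0$, the weighted arithmetic--geometric mean inequality gives
\[
\log\sum a_{ij}e^{t_i+t_j}=\max_q\sum q_{ij}\Big(t_i+t_j+\log\frac{a_{ij}}{q_{ij}}\Big).
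\]
Here $q$ runs over the compact convex set of symmetric nonnegative matrices of total mass $1$ that vanish wherever $a$ does. The sum on the right is affine in $t$, and it is concave and continuous in $q$. Its infimum over $t$ is $-\infty$ unless all row sums of $q$ equal $1/k$. The minimax theorem therefore yields
\begin{equation}\label{eq:dual}
c(a)=\sup\Big\{\prod_{q_{ij}>0}(a_{ij}/q_{ij})^{q_{ij}}\ :\ kq\text{ is symmetric and doubly stochastic}\Big\},
\end{equation}
which also holds for $a=0$. Hence $c$ is lower semicontinuous as well. Since $\kappa_k(x)$ is the minimum of $c(a)$ over the compact space of frames at $x$, it is continuous.

By \eqref{eq:dual} and Birkhoff's theorem, $c(a)>0$ if and only if $\prod_i a_{i\tau(i)}>0$ for some permutation $\tau$. By the Frobenius--K\"onig theorem, this fails exactly when $a$ vanishes on a block $I\times I'$ with $|I|+|I'|>k$. By symmetry, $a$ then also vanishes on $(I\cap I')\times(I\cup I')$, so we may assume $I\subset I'$.

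Finally let $k=n$, and let $W$ and $V$ be spanned by the $v_i$ with $i\in I$ and $i\in I'$ respectively. The expression $\ip{R(w,v)v}{w}$ is a semidefinite quadratic form in each variable, so its zeros in either variable form a subspace. This gives \eqref{eq:pair}. For the converse, take a frame adapted to $W\subset V$.
\end{proof}

\subsection{The polar part of the differential}
Let $F$ be a linear map from a $k$-dimensional to an $n$-dimensional Euclidean space. Choose orthonormal systems $e_1,\dots,e_k$ and $v_1,\dots,v_k$ with $Fe_i=\la_iv_i$ and $\la_i\ge0$, and put
\[
s(F)=\sum\la_i,\qquad J(F)=\prod\la_i .
\]
If $F$ is injective, write $F=OS$, where $S=(F^TF)^{1/2}$ and $O$ is an isometric embedding. On the set of injective maps, $s$ and $\log J$ are smooth, with gradients $O$ and $Y=OS^{-1}$.

If $\psi$ is even and convex, then $F\mapsto\sum\psi(\la_i)$ is convex (von Neumann; see \cite{Lewis}). In particular $s$ is convex. If $\psi$ is even and smooth, then $\psi(t)=\chi(t^2)$ with $\chi$ smooth, so $\sum\psi(\la_i)=\operatorname{tr}\chi(F^TF)$ is smooth. Its gradient sends $e_i$ to $\psi'(\la_i)v_i$.

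Given $\delta>0$, let $\psi$ be a mollification of $|t|$ by a nonnegative even kernel supported in $[-\delta,\delta]$. Put
\[
\Psi(F)=\sum\psi(\la_i),\qquad P=\Psi'(F).
\]
Then $0\le\psi'(\la_i)\le1$, we have $P=O$ when all $\la_i\ge\delta$, and
\begin{equation}\label{eq:Psi}
s(F)\le\Psi(F)\le\ip PF+k\delta .
\end{equation}

Now let $N^k$ be a Riemannian manifold, $f:N\to M$ a smooth map, and $F=df$. For a section $A$ of $T^*N\otimes f^*TM$ write $A_i=Ae_i$, $\nabla_jA_i=(\nabla_{e_j}A)e_i$ and $\Div A=\sum\nabla_iA_i$. We have $\nabla_iF_j=\nabla_jF_i$, and the Ricci identity reads
\begin{equation}\label{eq:Ricci}
\sum_j\nabla_j\nabla_iA_j=\nabla_i\Div A+A(\Ric_N e_i)+\sum_jR(F_j,F_i)A_j .
\end{equation}
Let $a_{ij}$ be the matrix of the frame $v_1,\dots,v_k$. By Definition \ref{def:kappa},
\begin{equation}\label{eq:K}
\mc K:=\sum_{i,j}a_{ij}\la_i\la_j\ \ge\ (\kappa_k\circ f)\,J(F)^{2/k}.
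\end{equation}

\begin{lem}\label{lem:polar}
On the set where $df$ is injective, every smooth function $p\ge0$ satisfies
\[
\ip{O}{\nabla\Div(pO)}\le\Delta p-\frac p2\,(\mc K+\Scal_N).
\]
\end{lem}

\begin{proof}
The tensor $\ip{O_i}{O_j}$ is the metric of $N$, so it is parallel. Its divergence gives
\begin{equation}\label{eq:first}
\ip{\Div O}{O_j}+\sum_i\ip{O_i}{\nabla_iO_j}=0 .
\end{equation}
We have $\Div(pO)=O\nabla p+p\Div O$. On differentiating and pairing with $O$, the first derivatives of $p$ cancel by \eqref{eq:first}, and
\[
\ip{O}{\nabla\Div(pO)}=\Delta p+p\ip O{\nabla\Div O}.
\]
Taking the divergence of \eqref{eq:first} and applying \eqref{eq:Ricci} with $A=O$, we get
\[
2\ip O{\nabla\Div O}+|\Div O|^2+Q+\Scal_N+\mc K=0,\qquad Q=\sum_{i,j}\ip{\nabla_iO_j}{\nabla_jO_i}.
\]
It remains to prove $Q\ge0$.

The expression $\nabla_iF_j=\la_j\nabla_iO_j+O(\nabla_iS)e_j$ is symmetric in $i$ and $j$. Its component normal to the image of $F$ gives $\la_j(\nabla_iO_j)^\perp=\la_i(\nabla_jO_i)^\perp$. So the normal components contribute nonnegatively to $Q$.

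For the tangential components put $\omega_{ijl}=\ip{\nabla_iO_j}{O_l}$ and $S_{ijl}=\ip{(\nabla_iS)e_j}{e_l}$. These are antisymmetric and symmetric in $j,l$ respectively, and
\begin{equation}\label{eq:curl}
\la_j\omega_{ijl}+S_{ijl}=\la_i\omega_{jil}+S_{jil}.
\end{equation}
The tangential contribution to $Q$ is $\sum\omega_{ijl}\omega_{jil}$. Terms with $l\in\{i,j\}$ vanish, and terms with $i=j$ are squares. Three distinct indices, say $1,2,3$, contribute $-2(xy+yz+zx)$, where $(x,y,z)=(\omega_{123},\omega_{231},\omega_{312})$. The cyclic sum of \eqref{eq:curl} gives
\[
\la_1(y+z)+\la_2(z+x)+\la_3(x+y)=0 .
\]
Thus $(x,y,z)$ is orthogonal to $(\la_1,\la_2,\la_3)$ for the quadratic form $xy+yz+zx$. This form has signature $(+,-,-)$ and is positive on $(\la_1,\la_2,\la_3)$. Hence $xy+yz+zx\le0$.
\end{proof}

\begin{prop}\label{prop:Bochner}
Suppose $\Ric_N\ge-r$. Let $p\ge0$ be a smooth function on $N$ such that all $\la_i>\delta$ on its support. Extend $pO$ by zero, and put $\Phi=\Psi(F)+p$. Then on all of $N$
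\[
\Delta\Phi\ \ge\ \sum_j\Psi''(\nabla_jF,\nabla_jF)+\ip P{\nabla\Div(F+pO)}-r\ip PF+\frac p2(\mc K+\Scal_N).
\]
\end{prop}

\begin{proof}
Since $\Psi$ is invariant under rotations of source and target,
\[
\Delta\Psi(F)=\sum_j\Psi''(\nabla_jF,\nabla_jF)+\sum_{i,j}\ip{P_i}{\nabla_j\nabla_jF_i}.
\]
By the symmetry of $\nabla F$ and \eqref{eq:Ricci}, the last sum equals
\[
\ip P{\nabla\Div F}+\sum_i\psi'(\la_i)\la_i\Ric_N(e_i,e_i)+\sum_{i,j}a_{ij}\psi'(\la_i)\la_i\la_j^2 .
\]
This is at least $\ip P{\nabla\Div F}-r\ip PF$. As $P=O$ near the support of $p$, adding the inequality of Lemma \ref{lem:polar} finishes the proof.
\end{proof}

\subsection{An elliptic system}
Let $\theta:\R\to[0,\infty)$ be smooth, nondecreasing, and zero on some half-line $(-\infty,t_0]$. For $F\in\operatorname{Hom}(\R^k,\R^n)$ put
\begin{equation}\label{eq:Sigma}
p=\theta(\log J(F)),\qquad p'=\theta'(\log J(F)),\qquad \Sigma(F)=F+pO .
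\end{equation}
Terms with a factor $p$ or $p'$ are understood to be zero where $J(F)<e^{t_0}$. Then $\Sigma$ is smooth. The linearization of $\Div\Sigma(Df)$ at $F$ has the symbol
\begin{equation}\label{eq:symbol}
\mc A(\xi)z=|\xi|^2z+p\,\dot O\xi+p'\ip{Y\xi}z\,O\xi\qquad(\xi\in\R^k,\ z\in\R^n),
\end{equation}
where $\dot O$ is the derivative of $O$ in the direction $z\otimes\xi$. Since $|O\xi|=|\xi|$ for every injective $F$,
\begin{equation}\label{eq:perp}
\ip{\dot O\xi}{O\xi}=0 .
\end{equation}

\begin{lem}\label{lem:elliptic}
The map $\mc A(\xi)$ is invertible for all $F$ and all $\xi\ne0$.
\end{lem}

\begin{proof}
We may assume that $F$ is injective. The map $z\mapsto\dot O\xi$ is symmetric and positive semidefinite, because $\ip{\dot O\xi}{z'}=s''(z\otimes\xi,z'\otimes\xi)$. By \eqref{eq:perp} it annihilates $O\xi$. So $O\xi$ is an eigenvector of $\mc A(\xi)$, with eigenvalue $|\xi|^2+p'\ip{S^{-1}\xi}\xi>0$. The map induced on the quotient by this line is positive definite.
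\end{proof}

The interior Schauder estimates hold for systems that are elliptic in this sense, uniformly over compact families of symbols (\cite{DN}). The next result will supply the second derivative bounds needed to apply them.

\begin{prop}\label{prop:Liouville}
Every smooth solution $f:\R^k\to\R^n$ of $\Div\Sigma(Df)=0$ with bounded gradient is affine.
\end{prop}

\begin{proof}
Let $\mc B$ be a closed ball about $0$ containing all values of $F=Df$. Choose $\delta>0$ such that all $\la_i>\delta$ on $\mc B\cap\{J\ge e^{t_0}\}$. Below, $c$ and $C$ are positive constants that depend only on $\theta$, $\mc B$ and the dimensions. Since $\Psi''$ is semidefinite and bounded on $\mc B$, Proposition \ref{prop:Bochner} gives
\begin{equation}\label{eq:sub}
\Delta\Phi\ge c\,|DP|^2 .
\end{equation}

\emph{Step 1: a second differential inequality.}
Let $A=2/\delta$. Choose a smooth even function $\phi$ with $\phi''>0$ and $\phi(t)=At-\log t$ for $t\ge\delta$. This is possible because $A-1/\delta>0$. The function $G(F)=\sum\phi(\la_i)$ is uniformly convex on $\mc B$, since $\phi(t)-ct^2$ is convex on a given bounded interval for small $c$. Put $\ell=A\Psi-G$. This function is smooth, and it equals $\log J$ where all $\la_i\ge\delta$. Hence $\nabla p=p'\nabla\ell$ along $f$.

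Write $B=\Div(pO)=O\nabla p+p\Div O$, so that $\Delta f=-B$. Near the support of $p$ we have $G'=AO-Y$. By Lemma \ref{lem:polar},
\begin{align*}
\Delta G(F)&\ge c|D^2f|^2-A\ip O{DB}+\ip Y{DB}\\
&\ge c|D^2f|^2-A\Delta p+\Div(Y^TB)-\ip{\Div Y}B .
\end{align*}
In the notation of \eqref{eq:curl},
\[
\Div Y=\sum_i\frac{\nabla_iO_i}{\la_i}-\sum_{i,l}\frac{S_{ili}}{\la_i\la_l}\,O_l .
\]
On the support of $p$ we have $|S_{ili}-S_{lii}|\le C|DP|$ by \eqref{eq:curl}, and $\sum_iS_{lii}/\la_i=\nabla_l\ell$. So $|\Div Y+Y\nabla\ell|\le C|DP|$ there. It follows that
\[
-\ip{\Div Y}B\ge p'\ip{S^{-1}\nabla\ell}{\nabla\ell}-C|DP||D^2f|\ge-C|DP||D^2f| .
\]
Put $H=\mathrm{Id}+p'S^{-1}$ and $b=p\,Y^T\Div O$. Then $H$ is symmetric, $\mathrm{Id}\le H\le C\,\mathrm{Id}$ and $|b|\le C|DP|$. Moreover $\nabla\ell+Y^TB=H\nabla\ell+b$ and $G+Ap=A\Phi-\ell$. Adding a large multiple of \eqref{eq:sub} absorbs the error term. We obtain a constant $A_1$ such that
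\begin{equation}\label{eq:strict}
\Div X\ge c|D^2f|^2,\qquad X=A_1\nabla\Phi-H\nabla\ell-b .
\end{equation}

\emph{Step 2: a Caccioppoli inequality.}
Write $X=\mc X(F)[D^2f]$, where $\mc X(F)$ is linear and depends smoothly on $F\in\mc B$. By \eqref{eq:symbol} and \eqref{eq:perp},
\begin{align*}
\ip{P\xi}{\mc A(\xi)z}&=|\xi|^2\big(\ip{P\xi}z+p'\ip{Y\xi}z\big),\\
\ip{\ell'(F)\xi}{\mc A(\xi)z}&=\ip{H\xi}\xi\ip{\ell'(F)\xi}z+p\ip{Y\xi}{\dot O\xi}.
\end{align*}
The right sides are the symbols of $\Delta\Phi$ and $\Div(H\nabla\ell+b)$, viewed as third order operators in $f$. With $U(F)=A_1P-\ell'(F)$ we thus have
\begin{equation}\label{eq:match}
\ip\xi{\mc X(F)[z\otimes\xi\otimes\xi]}=\ip{U(F)\xi}{\mc A(\xi)z}.
\end{equation}

Fix $\bar F\in\mc B$. In the standard coordinates, consider the vector field with components
\[
X_0^i=\sum_j\ip{U(\bar F)_j}{\partial_j\Sigma(F)_i}.
\]
It is divergence free because $f$ is a solution. Write $X-X_0=\mc Y(F)[D^2f]$. By \eqref{eq:match}, the constant coefficient operator $f\mapsto\Div(\mc Y(\bar F)[D^2f])$ has zero symbol, so it is zero. Therefore $X$ has the same divergence as $(\mc Y(F)-\mc Y(\bar F))[D^2f]$, whose norm is at most $C|F-\bar F||D^2f|$. Testing \eqref{eq:strict} against the square of a cutoff function now gives
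\begin{equation}\label{eq:Cacc}
\int_{B_{R/2}}|D^2f|^2\le\frac C{R^2}\int_{B_R}|Df-\bar F|^2\qquad(R>0,\ \bar F\in\mc B),
\end{equation}
where $B_R$ is the ball of radius $R$ about the origin.

\emph{Step 3: decay of small oscillation.}
Let $E_f(R)=\min_{\bar F}|B_R|^{-1}\int_{B_R}|Df-\bar F|^2$. The minimum is attained at the mean of $Df$, which lies in $\mc B$. We claim that there are $\eps_0>0$ and $\gamma\in(0,\frac14)$ such that
\begin{equation}\label{eq:decay}
E_f(R)\le\eps_0\quad\Longrightarrow\quad E_f(\gamma R)\le\tfrac12E_f(R).
\end{equation}
By Lemma \ref{lem:elliptic} and interior estimates, there is $C_0$ such that every $W^{1,2}$ solution $w$ of $\Div(\Sigma'(\bar F)Dw)=0$ on $B_1$, with $\bar F\in\mc B$, satisfies $E_w(\gamma)\le C_0\gamma^2E_w(1)$. Fix $\gamma$ with $C_0\gamma^2<\frac12$.

Suppose that no $\eps_0$ works. After rescaling we get solutions $f_j$ with gradients in $\mc B$, with $\eps_j^2=E_{f_j}(1)\to0$ and $E_{f_j}(\gamma)>\eps_j^2/2$. Let $\bar F_j$ be the mean of $Df_j$ on $B_1$, and let $w_j(y)=(f_j(y)-\bar F_jy-b_j)/\eps_j$, with $b_j$ chosen so that $w_j$ has mean zero. These maps are bounded in $W^{1,2}(B_1)$, and by \eqref{eq:Cacc} in $W^{2,2}(B_{1/2})$. Along a subsequence, $\bar F_j\to\bar F$, and $w_j\to w$ weakly in $W^{1,2}(B_1)$ and strongly in $W^{1,2}(B_{1/2})$. Taylor's formula for $\Sigma$ shows that $\Div(\Sigma'(\bar F)Dw)=0$. But $E_w(1)\le1$ and $E_w(\gamma)\ge\frac12$, a contradiction.

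\emph{Step 4: the oscillation is small on some arbitrarily large balls.}
Let $f_R(y)=(f(Ry)-f(0))/R$. By \eqref{eq:Cacc} these maps are bounded in $W^{2,2}_{\rm loc}$. So for some $R_j\to\infty$, the maps $f_{R_j}$ converge weakly in $W^{2,2}_{\rm loc}$ to a map $g$, and their gradients converge in $L^2_{\rm loc}$ and almost everywhere.

The function $\Phi$ is bounded and subharmonic, so its means over $B_R$ tend to its supremum. Hence $\Phi(Df_{R_j})$ tends to a constant in $L^1_{\rm loc}$. By \eqref{eq:sub}, the derivatives of $P(Df_{R_j})$ tend to zero in $L^2_{\rm loc}$. Passing to the limit in \eqref{eq:strict}, we find that in the weak sense
\begin{equation}\label{eq:super}
-\Div\big(H(Dg)\nabla\ell(Dg)\big)\ge c|D^2g|^2 .
\end{equation}
Thus $m=\ell(Dg)-\operatorname{ess\,inf}\ell(Dg)$ is a nonnegative supersolution of a uniformly elliptic scalar equation. The weak Harnack inequality \cite[Theorem 8.18]{GT} bounds its mean over $B_{2R}$ by $C\operatorname{ess\,inf}_{B_R}m$, which tends to zero as $R\to\infty$.

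Now rescale $g$ in the same way. The maps $g_R$ satisfy \eqref{eq:super} and are bounded in $W^{2,2}_{\rm loc}$. We have just shown that $\ell(Dg_R)$ tends to a constant in $L^1_{\rm loc}$, so its gradient tends weakly to zero in $L^2_{\rm loc}$. Along a subsequence $H(Dg_R)$ converges strongly in $L^2_{\rm loc}$. Then \eqref{eq:super} forces $D^2g_R\to0$ in $L^2_{\rm loc}$ along that subsequence. By the Poincar\'e inequality, $E_g(R_*)<\eps_0$ for some $R_*$. Hence $E_f(R_jR_*)<\eps_0$ for all large $j$.

To conclude, fix $R>0$ and define $i_j$ by $\gamma^{i_j+1}R_jR_*<R\le\gamma^{i_j}R_jR_*$. Iterating \eqref{eq:decay} gives $E_f(R)\le\gamma^{-k}2^{-i_j}\eps_0$. Since $i_j\to\infty$, the gradient $Df$ is constant on $B_R$.
\end{proof}

\subsection{Realizing cycles by manifolds}
Let $\Pi$ be the $k$-dimensional permutohedron. It is a simple polytope whose facets $\Pi_I$ are indexed by the nonempty proper subsets $I\subset\{0,\dots,k\}$, and a family of facets meets exactly when the subsets form a chain. Let $\epsilon_1,\dots,\epsilon_k$ be the standard basis of $\Z_2^k$. The \emph{Tomei manifold} $N_0$ is the quotient of $\Z_2^k\times\Pi$ by the identifications $(g,y)\sim(g+\epsilon_{|I|},y)$ for $y\in\Pi_I$. It is a closed smooth $k$-manifold (\cite{Tomei}).

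\begin{thm}[Gaifullin \cite{Gaifullin}]\label{thm:Gaifullin}
Let $z\ne0$ be an integral singular $k$-cycle in $M$. There are an integer $q\ge1$, an oriented, possibly disconnected covering $N\to N_0$ of degree $2^{-k}(k+1)!\,q\,|z|_1$, and a continuous map $f:N\to M$ with $f_*[N]=q[z]$.
\end{thm}

\begin{proof}
We recall Gaifullin's construction in order to verify the degree. Subdivide $z$ barycentrically, and number each new vertex by the dimension of the face of which it is the barycenter. This gives a homologous cycle $\sum_{a\in\mc S}\pm\sigma_a$ with $|\mc S|=(k+1)!\,|z|_1$, in which the $i$-th faces cancel for each $i$ separately. So $\sum\pm\sigma_a|_{\Delta_I}=0$ for every proper face $\Delta_I$ of $\Delta^k$. Consequently the set $\mc P_I$ of sign-reversing involutions of $\mc S$ that preserve $\sigma_a|_{\Delta_I}$ is nonempty.

On $\mc V=\mc S\times\prod_I\mc P_I\times\Z_2^k$ define
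\[
\iota_I(a,\Lambda,g)=(\Lambda_Ia,\ \Lambda',\ g+\epsilon_{|I|}),
\]
where $\Lambda'_{I'}=\Lambda_I\Lambda_{I'}\Lambda_I$ for $I'\subset I$, and $\Lambda'_{I'}=\Lambda_{I'}$ otherwise. The $\iota_I$ are involutions, and they commute for nested subsets. Let $N$ be the quotient of $\mc V\times\Pi$ by $(v,y)\sim(\iota_Iv,y)$ for $y\in\Pi_I$. The projection $\mc V\to\Z_2^k$ makes $N$ a covering of $N_0$ of degree $2^{-k}|\mc V|$, and the signs of the elements $a$ orient it.

There is a map $\pi:\Pi\to\Delta^k$ of degree one with $\pi(\Pi_I)\subset\Delta_I$. It is the simplicial map of barycentric subdivisions that sends center to center, and sends the barycenter of the face of a chain $I_1\subset I_2\subset\cdots$ to the barycenter of $\Delta_{I_1}$. The maps $\sigma_a\circ\pi$ fit together to give $f$. Each $a$ occurs $q=|\mc V|/|\mc S|$ times, so $f_*[N]=q[z]$.
\end{proof}

\section{Proofs of Theorems}

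\begin{proof}[Proof of Theorem \ref{thm:Schwarz}]
We may assume that $N$ is connected. By \cite{ES}, the given homotopy class contains a smooth harmonic map $f_0$. Let $L_0$ be its Lipschitz constant. Choose $r\ge0$ with $\Ric_N\ge-r$, and put $\eta=r+1$. Let $\Theta$ be a smooth nondecreasing function that equals $0$ on $(-\infty,1+\eps/2]$ and $1$ on $[1+\eps,\infty)$.

For a section $w$ of $f_0^*TM$ put $f=\exp_{f_0}w$ and $Z=\frac d{dt}\big|_{t=1}\exp_{f_0}(tw)$. The map $f$ is homotopic to $f_0$. For $T\ge0$ consider the equation
\begin{equation}\label{eq:PDE}
\Div(F+pO)=\eta Z,\qquad F=df,\quad p=T\,\Theta\big(\rho(f)J(F)\big).
\end{equation}
This is a quasilinear second order system for $w$ with smooth coefficients. It is elliptic by Lemma \ref{lem:elliptic}, so its $C^{2,\alpha}$ solutions are smooth.

For the corresponding lifts to the universal covers we have $Z=-\exp_f^{-1}f_0$, the gradient at $f$ of $\frac12d(\cdot,f_0)^2$. In a Hadamard manifold this function has Hessian at least the metric, and $\exp^{-1}$ is $1$-Lipschitz. Therefore
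\begin{equation}\label{eq:Z}
\ip{v_i}{\nabla_iZ}\ge\la_i-L_0 .
\end{equation}

\emph{Step 1: bounds independent of $T$.}
Let $w$ be a smooth solution. On the support of $p$ we have $\rho(f)J(F)\ge1+\eps/2$. So there is $\delta\in(0,1]$, depending on the solution, with all $\la_i>\delta$ on this support. By \eqref{eq:K} we also have there
\[
\tfrac12(\mc K+\Scal_N)\ge\beta:=\min\Big\{1,\ \tfrac12\big((1+\eps/2)^{2/k}-1\big)\Big\}>0 .
\]
Proposition \ref{prop:Bochner}, \eqref{eq:Z} and \eqref{eq:Psi} give
\[
\Delta\Phi\ \ge\ (\eta-r)\ip PF-\eta kL_0+\beta p\ \ge\ \beta\Phi-k(\eta L_0+1).
\]
Evaluating at a maximum of $\Phi$, we conclude that on all of $N$
\begin{equation}\label{eq:apriori}
s(df)+p\ \le\ L:=k(\eta L_0+1)/\beta .
\end{equation}
Next, pairing \eqref{eq:PDE} with $Z$ and using \eqref{eq:Z},
\[
\eta\int_N|Z|^2=-\int_N\ip{F+pO}{\nabla Z}\le kLL_0\Vol(N).
\]
The function $|Z|=|w|$ is $(L+L_0)$-Lipschitz, so it is uniformly bounded too.

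Fix $T_0>L$. If \eqref{eq:PDE} has a solution for $T=T_0$, then \eqref{eq:apriori} gives $\Theta(\rho(f)J(F))<1$. Hence $\rho(f)J(F)<1+\eps$, as required. It remains to find such a solution.

\emph{Step 2: higher derivatives.}
We claim that $|\nabla df|$ is bounded uniformly over all solutions with $T\in[0,T_0]$. Otherwise take solutions $(T_j,f_j)$ for which $m_j=\max|\nabla df_j|\to\infty$, with the maximum attained at $y_j$. We may assume $T_j\to T$ and $f_j(y_j)\to x$. Multiply both metrics by $m_j^2$, and use normal coordinates at $y_j$ and $f_j(y_j)$.

The singular values of $df_j$ are unchanged by this scaling, while the norms of $\nabla df_j$ and of the right side of \eqref{eq:PDE} are divided by $m_j$. So the rescaled maps are locally bounded in $C^2$, and by the Schauder estimates in every $C^m$. A subsequence converges smoothly on compact sets to a map $f:\R^k\to\R^n$ with bounded gradient and $|D^2f(0)|=1$. It solves $\Div\Sigma(Df)=0$, with $\theta(t)=T\Theta(\rho(x)e^t)$ in \eqref{eq:Sigma}. This contradicts Proposition \ref{prop:Liouville} and proves the claim.

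The Schauder estimates now show that the solutions $(T,w)$ with $T\in[0,T_0]$ form a compact set $\mc Z$ in the smooth topology.

\emph{Step 3: existence.}
For $T=0$, the section $w=0$ is a solution. It is the only one. Indeed, the squared distance is convex on $\widetilde M\times\widetilde M$ and $f_0$ is harmonic, so any solution satisfies $\frac12\Delta|w|^2\ge\ip Z{\Div F}=\eta|w|^2$. The linearization at $w=0$ is
\[
w\longmapsto\sum_i\nabla_i\nabla_iw+\sum_iR(w,df_0e_i)df_0e_i-\eta w .
\]
This operator is self-adjoint and negative definite, hence invertible.

Apply $(d\exp_{f_0})_w^{-1}$ to the difference of the two sides of \eqref{eq:PDE}. For large $m$ this defines a smooth map
\[
\mc F:[0,T_0]\times W^{m+2,2}(f_0^*TM)\to W^{m,2}(f_0^*TM),\qquad\mc F^{-1}(0)=\mc Z .
\]
By ellipticity, $\partial_w\mc F$ is Fredholm everywhere. Its index is zero, because it is invertible at $(0,0)$ and the domain is connected. Fredholm maps are locally proper, so $\mc F$ is proper on the closure of some open neighborhood $\mc U$ of the compact set $\mc Z$.

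Suppose that there is no solution with $T=T_0$. For all $\zeta$ near $0$, the set $\mc F^{-1}(\zeta)\cap\overline{\mc U}$ then lies in $\mc U$ and misses $\{T=T_0\}$, by properness. By properness and the inverse function theorem, it meets $\{T=0\}$ transversally in exactly one point. By the Sard--Smale theorem \cite{Smale} we may take $\zeta$ to be a regular value. We obtain a compact one-dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

Fix a metric with $\Scal\ge-1$ on the $k$-dimensional Tomei manifold $N_0$, and set
\[
c_k=\frac{2^k}{(k+1)!\,\Vol(N_0)} .
\]

\begin{prop}\label{prop:forms}
Let $M$ be closed and nonpositively curved, and let $\rho$ be smooth with $0\le\rho\le\kappa_k^{k/2}$. Let $\omega$ be a closed $k$-form with $|\omega(v_1,\dots,v_k)|\le\rho(x)$ for all $x$ and all orthonormal $v_1,\dots,v_k\in T_xM$. Then $c_k|\ip{[\omega]}\alpha|\le\|\alpha\|_1$ for every $\alpha\in H_k(M;\R)$.
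\end{prop}

\begin{proof}
Let $z\neq0$ be an integral cycle, and take $q$, $N$ and $f$ from Theorem \ref{thm:Gaifullin}. Give $N$ the metric pulled back from $N_0$, and deform $f$ by Theorem \ref{thm:Schwarz}. Then
\[
q\,|\ip{[\omega]}{[z]}|=\Big|\int_Nf^*\omega\Big|\le(1+\eps)\Vol(N)=(1+\eps)\,\frac{q\,|z|_1}{c_k}.
\]
Letting $\eps\to0$ gives $c_k|\ip{[\omega]}{[z]}|\le|z|_1$. By homogeneity this holds for rational cycles. The real cycles supported on a given finite set of simplices form a subspace defined over $\mathbb Q$, so it holds for them by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After passing to a double cover we may assume that $M$ is oriented. Proposition \ref{prop:forms} with $k=n$, $\omega=\rho\,dV$ and $\alpha=[M]$ gives $\|M\|\ge c_n\int_M\rho\,dV$ for every smooth $\rho$ with $0\le\rho\le\kappa^{n/2}$. Since $\kappa$ is continuous, such functions approximate $\kappa^{n/2}$ uniformly.
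\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degrees}]
If $\kappa_k>0$ everywhere, we may take $\rho$ to be a positive constant. By Proposition \ref{prop:forms}, every class in $H^k(M;\R)$ then defines a functional on cycles that is bounded for $|\cdot|_1$. A Hahn--Banach extension to all chains is a bounded cocycle representing the class.

Now suppose that $\Ric_{r+1}<0$ at $x$ and $\kappa_k(x)=0$. Take $I\subset I'$ as in Lemma \ref{lem:kappa}, and note that $I\neq\emptyset$. For $i\in I$, the kernel of $R(\cdot,v_i)v_i$ contains all $v_j$ with $j\in I'$. Hence $k<|I|+|I'|\le2r$. So $\kappa_k(x)>0$ whenever $2r\le k\le n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
By Theorem \ref{thm:main} and the continuity of $\kappa$, it suffices to show $\kappa(x)>0$. In case (a) this is the previous paragraph with $k=n$ and $r=\lfloor n/2\rfloor$.

In case (b), suppose $\kappa(x)=0$. Take $I\subset I'$ as in Lemma \ref{lem:kappa} and put $m=n-|I'|$. Then $m+1\le|I|\le n-m$, so $m\le(n-1)/2$. The row sums of $(a_{ij})$ lie in $[\mu_-,\mu_+]$, and therefore
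\[
(m+1)\mu_-\le\sum_{i\in I}\sum_{j}a_{ij}=\sum_{j\notin I'}\sum_{i\in I}a_{ij}\le m\mu_+ .
\]
Since $\frac m{m+1}\le\frac{n-1}{n+1}$, this contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Einstein}]
In case (a), every row sum of $(a_{ij})$ equals $n-1$. Taking $q=a/(n(n-1))$ in \eqref{eq:dual} gives $\kappa\ge n(n-1)$. In case (b), the arithmetic--geometric mean inequality gives $\kappa\ge n(n-1)|K_{\max}|$. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Concluding remarks}

We have made no attempt to optimize $c_n$. The opposite inequality, with $|\Scal|$ in place of $\kappa$, is a case of an integral scalar curvature bound proposed by Gromov, for which a proof is given in the preprint \cite{OAI}. We have not used it. For nonpositively curved Einstein metrics the two integrands coincide.

Conjecture \ref{conj:Gromov} itself is not settled here. By Theorem \ref{thm:main}, a counterexample would have $\kappa\equiv0$. At every point it would therefore carry subspaces $W\subset V$ with
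\[
1\le\operatorname{codim}V<\dim W,
\]
such that all planes spanned by a vector of $W$ and a vector of $V$ have zero curvature. The same description holds, at the points of negative Ricci curvature, for a counterexample to the one-point strengthening proposed in \cite{CW2}. Both conjectures would thus follow from the next statement, which involves only the curvature tensor and which we have not been able to prove.

\begin{conj}
If $M$ is closed and nonpositively curved and $\kappa\equiv0$, then the Ricci tensor is degenerate at every point.
\end{conj}

\begin{thebibliography}{99}

\bibitem{BK} M. Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\mathrm{SL}_3\R/\mathrm{SO}(3)$}, Geom. Dedicata \textbf{125} (2007).

\bibitem{CRW1} C. Connell, Y. Ruan and S. Wang, \emph{Nonpositively curved $4$-manifolds with zero Euler characteristic}, arXiv:2309.15766.

\bibitem{CRW2} C. Connell, Y. Ruan and S. Wang, \emph{Simplicial volume and isolated, closed totally geodesic submanifolds of codimension one}, arXiv:2410.19981.

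\bibitem{CW1} C. Connell and S. Wang, \emph{Positivity of simplicial volume for nonpositively curved manifolds with a Ricci-type curvature condition}, arXiv:1704.00099.

\bibitem{CW2} C. Connell and S. Wang, \emph{Some remarks on the simplicial volume of nonpositively curved manifolds}, arXiv:1801.08597.

\bibitem{DN} A. Douglis and L. Nirenberg, \emph{Interior estimates for elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{8} (1955).

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem{Gaifullin} A. A. Gaifullin, \emph{Universal realisators for homology classes}, Geom. Topol. \textbf{17} (2013).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GM} E. Giusti and M. Miranda, \emph{Sulla regolarit\`a delle soluzioni deboli di una classe di sistemi ellittici quasi-lineari}, Arch. Rational Mech. Anal. \textbf{31} (1968).

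\bibitem{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem{Gurvits} L. Gurvits, \emph{Classical complexity and quantum entanglement}, J. Comput. System Sci. \textbf{69} (2004).

\bibitem{HJW} S. Hildebrandt, J. Jost and K.-O. Widman, \emph{Harmonic mappings and minimal submanifolds}, Invent. Math. \textbf{62} (1980).

\bibitem{IY} H. Inoue and K. Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982).

\bibitem{KW} I. Kim and X. Wan, \emph{Positivity of simplicial volume for closed nonpositively curved four-manifolds with nonzero Euler characteristic}, arXiv:2506.09524.

\bibitem{LS} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. \textbf{197} (2006).

\bibitem{Lewis} A. S. Lewis, \emph{The convex analysis of unitarily invariant matrix functions}, J. Convex Anal. \textbf{2} (1995).

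\bibitem{Llarull} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998).

\bibitem{Nester} J. M. Nester, \emph{A gauge condition for orthonormal three-frames}, J. Math. Phys. \textbf{30} (1989).

\bibitem{OAI} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint, 2026, github.com/openai/math.

\bibitem{Savage} R. P. Savage, Jr., \emph{The space of positive definite matrices and Gromov's invariant}, Trans. Amer. Math. Soc. \textbf{274} (1982).

\bibitem{Smale} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965).

\bibitem{Tomei} C. Tomei, \emph{The topology of isospectral manifolds of tridiagonal matrices}, Duke Math. J. \textbf{51} (1984).

\end{thebibliography}

\end{document}
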